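\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\bp}{\bar\partial}
\newcommand{\al}{\alpha}
\newcommand{\ls}{\lesssim}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Lipschitz contact discontinuities]{Lipschitz Contact Discontinuities with Corners and Junctions in Ideal Compressible Magnetohydrodynamics}
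\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove local existence, uniqueness and continuous dependence for ideal compressible magnetohydrodynamics (MHD) with a density of bounded variation and compatible initial data. The variation of the density in each magnetic flux tube is assumed to be at most a constant times the flux of the tube. In 3D the density must also be smooth in one direction across the field. In 2D the result covers every finite network of Lipschitz contact discontinuities transversal to the magnetic field, with corners, crossings and multiple junctions, whereas the previous theory needed an $H^4$ interface without junctions. Neither surface tension nor a Rayleigh--Taylor sign condition is imposed. The regularity of the interface is optimal: in our class of solutions, a discontinuity surface must be Lipschitz wherever the pressure has a nonzero derivative along the field. The solutions are limits of smooth ones, whose lifespan is shown to be independent of the thickness and the curvature of the transition layers.
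\end{abstract}

\maketitle

\section{Introduction}

\subsection{Eulerian formulation}
An inviscid, perfectly conducting gas in the periodic box $\T^3=(\R/\mathbb Z)^3$ obeys
\begin{equation}\label{MHD}
\begin{cases}
\dt\varrho+\Div(\varrho u)=0,\\
\dt(\varrho u)+\Div(\varrho u\otimes u-B\otimes B)+\nabla(P+\frac12|B|^2)=\varrho f,\\
\dt B-\curl(u\times B)=0,\qquad \Div B=0,\\
\dt(\varrho S)+\Div(\varrho uS)=0.
\end{cases}
\end{equation}
The unknowns are the density $\varrho$, the velocity $u$, the magnetic field $B$ and the entropy $S$. The pressure is $P=\varrho^\gamma e^S$ with $\gamma>1$. The body force $f$, which may be zero, is given, and it is smooth and bounded with all its derivatives on $[0,\infty)\times\T^3$.

A contact discontinuity is a surface that moves with the gas and is crossed by the magnetic field. Across it $\varrho$ and $S$ jump, while $u$, $B$ and $P$ are continuous. This description makes sense for surfaces that are not smooth, and such surfaces cannot be avoided when three gases meet. We ask how rough a contact discontinuity can be if \eqref{MHD} is to have a unique solution with Lipschitz velocity.

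\subsection{Related works}
Without a magnetic field, the motion of an interface between two ideal fluids is in general ill-posed in Sobolev spaces, even if the interface is smooth; see Ebin \cite{E}. For \eqref{MHD}, Morando, Trakhinin and Trebeschi \cite{MTT} constructed smooth contact discontinuities in 2D under the Rayleigh--Taylor sign condition. Trakhinin and Wang \cite{TW} treated the problem with surface tension. The closest work to ours is that of Wang and Xin \cite{WX}, who proved local well-posedness in 2D and 3D with neither assumption, for an interface of class $H^m$, $m\ge4$. For incompressible MHD with a field tangent to a free boundary, the sharp theory of Ifrim, Pineau, Tataru and Taylor \cite{IPTT} works in $H^s$, $s>d/2+1$, where the boundary is better than $C^{1,1/2}$. The stratified solutions of Corli and Gu\`es \cite{CG} may be rough across a foliation, but they are smooth along its leaves.

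Isolated corners have been treated in one-phase inviscid problems: see Wu \cite{Wu} and C\'ordoba, Enciso and Grubic \cite{CEG} for water waves with angled crests, and Huang, Li and Wang \cite{HLW} for compressible capillary waves with acute contact angles. General discontinuous densities can be handled for viscous fluids, where parabolic smoothing is available; see Danchin and Mucha \cite{DM} and Fanelli and Mart\'inez-Martini \cite{FM}.

The proofs in \cite{MTT,TW,WX} flatten the interface and differentiate along it several times, which is impossible at a corner or a junction. To our knowledge, existence for \eqref{MHD} has been open even for a 2D contact discontinuity with one corner. Here we treat arbitrary finite networks of Lipschitz curves transversal to the field, and we show that the Lipschitz condition cannot be weakened in our class of solutions.

\subsection{Lagrangian reformulation}
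We consider initial magnetic fields that are deformations, of any size, of the uniform field $e_3$. That is,
\[
B_0\circ\eta_0=J_0^{-1}\p_3\eta_0,\qquad J_0=\det\nabla\eta_0>0,
\]
for a bi-Lipschitz map $\eta_0$ with $\eta_0-x$ periodic. Thus $x'=(x_1,x_2)$ labels the field lines and $x_3$ runs along them. Put
\[
\rho=J_0\,\varrho_0\circ\eta_0,\qquad \kappa=J_0^\gamma\,P_0\circ\eta_0 .
\]
Throughout the paper $\kappa$ is a fixed smooth positive function, and $\rho$ is rough. This is the situation when $\eta_0$ and the initial pressure are smooth and the density jumps.

Let $\dt\eta=u(t,\eta)$, $\eta(0)=\eta_0$, and set $J=\det\nabla\eta$ and $(v,b,p)=(u,B,P)\circ\eta$. The Eulerian gradient becomes $D=(\nabla\eta)^{-T}\nabla$. Conservation of mass and entropy, together with Cauchy's formula for a frozen-in field, gives
\begin{equation}\label{cauchy}
\varrho\circ\eta=J^{-1}\rho,\qquad p=\kappa J^{-\gamma},\qquad b=J^{-1}\p_3\eta,\qquad b\cdot D=J^{-1}\p_3,\qquad D\cdot b=0.
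\end{equation}
We keep the letter $\varrho$ for $\rho/J$, and we write
\[
q=p+\tfrac12|b|^2,\qquad g=Dq,\qquad a=\dt^2\eta-f(t,\eta).
\]
Then \eqref{MHD} reduces to a single equation for $\eta$:
\begin{equation}\label{L}
\rho a+Jg=\p_3b,\qquad (\eta,\dt\eta)|_{t=0}=(\eta_0,v_0).
\end{equation}
Conversely, changing variables in the weak formulation shows that a bi-Lipschitz solution of \eqref{L} gives a weak solution of \eqref{MHD}.

As in polyconvex elasticity (see \cite{DST}), it is useful to regard the Jacobian as a separate variable. Set $Z=(\p_3\eta,J)$ and $\Pi=(b,-q)$. Then
\begin{equation}\label{W}
\Pi=\nabla_ZW(x,Z),\qquad W(x,z,J)=\frac{|z|^2}{2J}+\frac{\kappa(x)J^{1-\gamma}}{\gamma-1}.
\end{equation}
The Hessian $W''$ in $Z$ is positive definite on the convex set $\{J>0\}$, since its quadratic form is $J^{-1}|\dot z-b\dot J|^2+\gamma\kappa J^{-\gamma-1}\dot J^2$.

\subsection{Equations for the vorticity, the current and the total pressure}
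Let $\omega=D\times v$ and $j=D\times b$. Equation \eqref{L} can be written as
\begin{equation}\label{Dp}
Dp=j\times b-\varrho a,\qquad\text{and in particular}\qquad \p_3p=-\rho\,a\cdot b .
\end{equation}
Below, $*$ denotes a bilinear expression whose coefficients are smooth functions of $(x,\nabla\eta)$.

\begin{prop}
Let $\mathsf S=J\big(I+(\gamma p)^{-1}(|b|^2I-b\otimes b)\big)$. Smooth solutions of \eqref{L} satisfy
\begin{equation}\label{oj}
\rho\,\dt\omega-\p_3j=F^1,\qquad \mathsf S\,\dt j-\p_3\omega=F^2,\qquad JD\cdot g=\sigma,
\end{equation}
where
\begin{align*}
F^1&=a\times(D\rho-\varrho DJ)+\nabla b*\nabla b+\rho\,\nabla v*\nabla v+\rho\,(\curl f)(t,\eta),\\
F^2&=J\dt\Big(\frac{\varrho\, b\times a}{\gamma p}\Big)+\nabla v*\nabla\Pi,\\
\sigma&=-a\cdot(D\rho-\varrho DJ)+\nabla b*\nabla b+\rho\,\nabla v*\nabla v-\rho\,\dt^2\log J+\rho\,(\Div f)(t,\eta).
\end{align*}
\end{prop}

\begin{proof}
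We have $[\dt,D_i]=-D_iv\cdot D$, $D\cdot v=\dt\log J$ and $JD\varrho=D\rho-\varrho DJ$. The curl and the divergence of $\varrho a+g=(b\cdot D)b$ give the first and third equations.

Next, $\dt b=(b\cdot D)v-b\,D\cdot v$ and $D\cdot v=-\gamma^{-1}\dt\log p$. Hence
\[
\dt j-(b\cdot D)\omega=b\times D(D\cdot v)+\nabla v*\nabla b=-\dt\Big(\frac{b\times Dp}{\gamma p}\Big)+\nabla v*\nabla\Pi .
\]
By \eqref{Dp}, $b\times Dp=(|b|^2I-b\otimes b)j-\varrho\, b\times a$. Since $\dt b$ and $\dt p$ are linear in $\nabla v$, the second equation follows after multiplication by $J$.
\end{proof}

\section{Main results}

\subsection{Statement of the results}
For a space $E$ of functions of $x_3\in\T$, let $L^r_\perp E=L^r(\T^2_{x'};E)$. We use
\[
X=L^\infty_\perp L^2,\qquad X^{\pm1}=L^\infty_\perp H^{\pm1},\qquad \cH^{\pm1}=L^2_\perp H^{\pm1}.
\]
For $\al\in\mathbb N^2$ write $\bp^\al=\dt^{\al_0}\p_1^{\al_1}$ and $w_\al=\bp^\al w$. We call these derivatives tangential; for 2D flows, which do not depend on $x_1$, they are just time derivatives. Fix the integers
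\[
n=10,\qquad m=n+2=12,\qquad k=2n+1=21,
\]
which we have not tried to optimize.

For $M\ge1$, let $\cR(M)$ be the set of functions $\rho\ge M^{-1}$ such that, for $0\le l\le k$,
\begin{equation}\label{R}
\norm{\p_1^l\rho}_{L^\infty}\le M,\qquad |\nabla\p_1^l\rho|(O\times\T)\le M|O|\quad\text{for every open }O\subset\T^2 .
\end{equation}
Here $|\nabla\p_1^l\rho|$ is the total variation measure, and the area $|O|$ is the magnetic flux of the tube $O\times\T$. For smooth $\rho$, the second condition says that $\norm{\nabla\p_1^l\rho}_{L^\infty_\perp L^1}\le M$. The set $\cR(M)$ is closed in $L^2$ and stable under mollification.

Let $Y=(\eta-x,Z)$ and $\Delta_hw=w(\cdot+he_2)-w$. Define $\cN=\mathcal E+\mathcal L+\mathcal I$ by
\begin{align*}
\mathcal E&=\sum_{|\al|\le k}\norm{(v_\al,Y_\al)}_{L^2},\qquad
\mathcal L=\norm{J^{-1}}_{L^\infty}+\sum_{|\al|\le m}\norm{(\nabla v_\al,\nabla Y_\al)}_X,\\
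\mathcal I&=\sum_{m\le|\al|\le k}\ \sup_{0<h\le1}h^{-\frac{k-|\al|}{k-m}}\norm{\Delta_hY_\al}_{L^2}.
\end{align*}
For smooth data, the time derivatives in $\cN(0)$ are computed from \eqref{L}. As in every hyperbolic transmission problem, regularity in time requires compatibility conditions. We impose them in the following form.

\begin{defn}
The data $(\rho,\eta_0,v_0)$ are \emph{$M$-compatible} if they are the $L^2$ limit of smooth data $(\rho^\nu,\eta_0^\nu,v_0^\nu)$ with $\rho^\nu\in\cR(M)$, $J^\nu_0>0$ and $\cN^\nu(0)\le M$.
\end{defn}

\begin{defn}\label{regular}
A \emph{regular solution} on $[0,T]$ is a family of uniformly bi-Lipschitz maps $\eta(t)$ with $J>0$ and
\[
\eta-x\in W^{3,\infty}(0,T;W^{1,\infty}(\T^3)),\qquad \nabla Z\in W^{1,\infty}(0,T;X),\qquad j\in L^\infty((0,T)\times\T^3),
\]
which satisfies \eqref{L} almost everywhere.
\end{defn}

For a regular solution the velocity is Lipschitz in space, and so is the pressure, by \eqref{Dp}. Since $\Div B=0$ and $\curl B$ is bounded, the Calder\'on--Zygmund inequality gives
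\begin{equation}\label{CZ}
\norm{\nabla b}_{L^r}\le Cr,\qquad 2\le r<\infty .
\end{equation}

Our main result is the following.

\begin{thm}\label{main}
For every $M\ge1$ there are $T_0>0$ and $C_0$ with the following properties.

\textup{(i)} For all $M$-compatible data, \eqref{L} has a unique regular solution on $[0,T_0]$, and $\cN\le C_0$ on this interval. At every time $t\le T_0$, the triple $(\rho,\eta(t),v(t))$ is $C_0$-compatible for the problem started at that time.

\textup{(ii)} Let $\eta,\tilde\eta$ be regular solutions on some interval $[0,T]$, with densities $\rho,\tilde\rho\in\cR(M)$. Then
\begin{equation}\label{stab}
d(t):=\norm{(\tilde v-v,\ \tilde Y-Y,\ \tilde\rho-\rho)(t)}_{L^2}\le C\,d(0)^\theta,\qquad 0\le t\le T,
\end{equation}
where $C$ and $\theta>0$ depend only on $M$, $T$ and the bounds in Definition \ref{regular}.
\end{thm}

We next describe large data to which the theorem applies. Let $\Gamma_0$ be a finite union of Lipschitz graphs $x_3=\varphi(x_2)$, each defined over a closed interval or over $\T$. The graphs may meet or cross in any way. Split $\T^2\setminus\Gamma_0$ into finitely many disjoint open sets $\Omega_i$, and put
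\begin{equation}\label{network}
\Gamma=\T\times\Gamma_0,\qquad \rho=\sum_i\rho_i(x)\mathbf 1_{\Omega_i}(x_2,x_3),\qquad 0<\rho_i\in C^\infty(\T^3).
\end{equation}
Call a smooth motion $\bar\eta$ \emph{inertial} if $\dt^2\bar\eta=0$ and $\bar J\bar g=\p_3\bar b$ for small $t\ge0$. Every smooth magnetostatic equilibrium is inertial. For constant $\kappa$, so is every shear $\bar\eta=x+tw(x')e_3$. A smooth function is \emph{flat} on a set if it vanishes there with all its derivatives.

\begin{prop}\label{data}
In each of the following cases the data are $M$-compatible for some $M$.

\textup{(i)} The density is given by \eqref{network}; $\eta_0$ and $v_0$ are smooth, with $J_0>0$; the difference $(\eta_0,v_0)-(\bar\eta,\dt\bar\eta)|_{t=0}$ is flat on $\Gamma$ for some inertial $\bar\eta$; and $f$ is flat on $\{0\}\times\eta_0(\Gamma)$.

\textup{(ii)} The density is any element of $\cR(M')$; $\kappa$ is constant; $(\eta_0,v_0)=(x,0)$; and $f$ is flat on $\{0\}\times\T^3$. In this case $M$ depends on $\rho$ only through $M'$.
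\end{prop}

Case (i) includes waves of any amplitude falling on the network. They may start arbitrarily close to it, and their support may touch it. In case (ii) the gas is set in motion by a force.

The Lipschitz condition in \eqref{network} is necessary in the following sense.

\begin{thm}\label{sharp}
Let $\rho$ be bounded and positive. Suppose that in a box $O\times(c_1,c_2)$ it equals $\rho_-$ below and $\rho_+$ above a continuous graph $x_3=\varphi(x')\in(c_1,c_2)$, where $\rho_-\ne\rho_+$ are constants. Suppose that \eqref{L} has a regular solution with $a\cdot b\neq0$ at the point $(x_*',\varphi(x_*'))$ at some time. Then $\varphi$ is Lipschitz near $x_*'$.
\end{thm}

\begin{rem}
If the data, $\kappa$ and $f$ are invariant under translation and reflection in the first coordinate, then so is the solution, by uniqueness. This gives the 2D theory. There \eqref{R} asks only that $\rho$ be bounded and that $|\nabla\rho|(I\times\T)\le M|I|$ for all intervals $I$. The density need not be smooth in any direction, and corners may be dense on the interfaces.
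\end{rem}

\begin{rem}
By \eqref{Dp}, the jump of $\p_3p$ across an interface is $-(\rho_+-\rho_-)\,a\cdot b$. Our solutions realize both signs of this Rayleigh--Taylor coefficient. Indeed, take $\kappa=1$ and $\eta^0=x+\chi(t)\psi(x_3)e_3$, with $\chi$ small, flat at $0$ and positive for $t>0$. This solves \eqref{L} with $\rho=1$ for a force as in Proposition \ref{data}(ii), and $a\cdot b=\gamma\chi\psi''J^{-\gamma-1}$. Keep this force and take $\rho=1+\epsilon\mathbf 1_{\Omega_1}$. By \eqref{stab} and the bound on $\cN$, the function $a\cdot b$ converges uniformly on $[0,T_0]\times\T^3$ as $\epsilon\to0$. So at time $T_0$, for small $\epsilon$, it has the sign of $\psi''$ at any prescribed point of $\Gamma$ where $\psi''\ne0$.
\end{rem}

\begin{rem}
Compared with \cite{WX}, we need much less regularity of the interface but more regularity in time, so neither result contains the other. We do not give an intrinsic description of all compatible data. In 3D the flow depends on all three variables, but interfaces that are merely Lipschitz in both $x_1$ and $x_2$ are not covered.
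\end{rem}

Existence in Theorem \ref{main} follows from a uniform estimate for smooth solutions.

\begin{thm}\label{uniform}
For every $M\ge1$ there are $T_0>0$ and $C_0$ such that, for smooth data with $\rho\in\cR(M)$, $J_0>0$ and $\cN(0)\le M$, the smooth solution of \eqref{L} exists on $[0,T_0]$ and satisfies $\cN\le C_0$ there.
\end{thm}

\subsection{Strategy of the uniform estimates}
The rough coefficient $\rho$ multiplies only the acceleration, so \eqref{L} can be differentiated by $\bp$. The energy of $\xi=\eta_\al$ controls $\dt\xi$, $\p_3\xi$ and $J_\al$, but not $\p_2\xi$. Correcting the total pressure in the manner of Alinhac \cite{A} produces the term $\int J(D^2q)\xi\cdot\xi$, whose singular part is the Rayleigh--Taylor boundary integral. Here we use two devices of Wang and Xin \cite{WX}. By \eqref{cauchy}, the magnetic field needs no correction involving $\xi$. Moreover, the trace inequality along field lines makes the Rayleigh--Taylor term of lower order.

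Three further points allow us to dispense with a smooth interface. First, the trace argument needs only $D^2q\in X^{-1}$, and this follows from \eqref{L} and \eqref{R}, whatever the geometry of the jump set. We include all tangential derivatives of order above $k/2$ in the good unknowns. The energy estimate then requires no bound on $\p_2$ of any derivative of order above $m$.

Second, we never divide the equations by a coefficient in order to solve for $\p_2$. Instead we view the first two equations in \eqref{oj} as a hyperbolic system on each field line. Its coefficients have bounded variation, and its sources, including $\nabla\rho$, are integrable along the line. A sidewise energy estimate (see \cite{FZ}) controls it without loss of derivatives.

Third, $\nabla b$ is not expected to be bounded near a corner, and singular integrals are not bounded on $X$. However, the source $\sigma$ in \eqref{oj} lies in $L^\infty_\perp L^1$, and the gradient of the Newton potential maps this space into $X$ without any cancellation. Tangential derivatives are placed on the kernel in Lagrangian variables, as in the study of particle trajectories (see \cite{CVW}).

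Uniqueness follows from a difference estimate with a logarithmic loss, which is closed by Yudovich's argument \cite{Y}.

\subsection{Notation}
All constants may depend on $\gamma$, $\kappa$ and $f$. Integrals without a domain are over $\T^3$. For a vector field $w$ we put $(Dw)_{il}=D_iw_l$.

On the circle, $H^1$ acts on $H^{\pm1}$ by multiplication, $L^1\subset H^{-1}$, and $\norm{w}_{L^\infty}^2\le C\norm w_{L^2}\norm w_{H^1}$. Applying these facts on each field line gives
\begin{equation}\label{prod}
X^1\cdot X^{\pm1}\subset X^{\pm1},\quad X^1\cdot\cH^{\pm1}\subset\cH^{\pm1},\quad X\cdot X\subset L^\infty_\perp L^1\subset X^{-1},\quad X\cdot L^2+X^{-1}\cdot\cH^1\subset\cH^{-1},
\end{equation}
and the trace estimates
\begin{equation}\label{trace}
\norm{w\xi}_{L^2}\le C\norm w_X\norm\xi_{L^2}^{1/2}\norm\xi_{\cH^1}^{1/2},\qquad
\Big|\int H\xi\cdot\xi\Big|\le C\norm H_{X^{-1}}\norm\xi_{L^2}^{1/2}\norm\xi_{\cH^1}^{3/2}.
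\end{equation}

\section{Transported estimates}\label{sec3}

In Sections \ref{sec3}--\ref{sec5}, $\eta$ is a smooth solution on $[0,T]$, $T\le1$, with smooth $\rho\in\cR(M)$, and
\begin{equation}\label{boot}
\cN(0)\le M\le A,\qquad \sup_{[0,T]}\cN\le A .
\end{equation}
We write $C_A$ for constants depending on $A$. The symbol $\ls$ is reserved for constants that depend on $M$ but \emph{not} on $A$. We assume that $T\le T_*(A)$, where $T_*(A)$ is so small that $T^{1/2}C_A\le1$ for each of the finitely many constants $C_A$ below. The goal is to prove $\cN\ls1$.

\begin{lem}\label{transport}
On $[0,T]$ we have $\norm{Y_\al}_X\le C_A$ for $|\al|\le m+3$. Moreover, $J^{-1}\ls1$ and
\begin{align*}
\norm{(\nabla v_\al,\nabla Y_\al)}_X&\ls1\quad(|\al|\le m-1),&\norm{\nabla\eta_\al}_X&\ls1\quad(|\al|\le m),\\
\norm{(v_\al,Y_\al)}_{L^2}&\ls1\quad(|\al|\le k-1),&\norm{(\eta-x)_\al}_{L^2}&\ls1\quad(|\al|\le k),\\
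\norm{Y_\al}_X&\ls1\quad(|\al|\le m+2).
\end{align*}
\end{lem}

\begin{proof}
Let $|\al|\le m+3$ and $E=H^1(\T_{x_1};L^2(\T_{x_3}))$. Since $k-m=9$, the definition of $\cN$ gives
\[
\norm{Y_\al}_{L^2(\T_{x_2};E)}+h^{-5/9}\norm{\Delta_hY_\al}_{L^2(\T_{x_2};E)}\le C\cN .
\]
As $5/9>1/2$, we have $B^{5/9}_{2,\infty}(\T;E)\subset L^\infty(\T;E)\subset X$. Hence $\norm{Y_\al}_X\le C\cN$ at each time, which proves the first claim.

Each of the other quantities is $\ls1$ at $t=0$, and its time derivative is at most $C_A$ in the same norm. Integration in time completes the proof.
\end{proof}

We record some consequences. The vector $Y$ contains $\p_3\eta$, so bounds for $Y_\al$ and $\nabla Y_\al$ in $X$ give bounds for $(\eta-x)_\al$ and $\nabla\eta_\al$ in $X^1\subset L^\infty$. In particular $\nabla\eta$ and its inverse are bounded. The map $\eta(t)$ is a proper local diffeomorphism of $\R^3$, hence a diffeomorphism, and its bi-Lipschitz constant is $\ls1$. The matrices $W''$ and $\mathsf S$ are uniformly positive definite.

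If $\Phi$ is a smooth function of $(x,\nabla\eta)$, the chain rule gives
\begin{equation}\label{Phi}
\norm{\Phi_\al}_{X^1}\ls1\quad(|\al|\le m-1);\qquad \norm{\Phi_\al}_X\ls1,\quad\norm{\Phi_\al}_{X^1}\le C_A\quad(|\al|=m).
\end{equation}
In a product of tangential derivatives of $Y$ of total order at most $k$, all factors but one have order at most $n$ and are bounded. Therefore smooth functions of $(t,x,Y)$, such as $\Pi$, $J^{-1}$, $\log J$ and $f(t,\eta)$, obey the same $L^2$ and $X$ bounds as $Y$ does in \eqref{boot} and Lemma \ref{transport}. Finally,
\begin{equation}\label{acc}
\norm{a_\al}_{L^\infty}\ls1\quad(|\al|\le m),\qquad \norm{a_\al}_X\le C_A\quad(|\al|=m+1).
\end{equation}

\begin{lem}\label{glem}
Put $\hat g^\beta=g_\beta+\varrho\,\dt v_\beta$. Then
\begin{align}
&\norm{g_\beta}_X\ls1&&(|\beta|\le n+1),\label{g1}\\
&\norm{\nabla g_\beta}_{X^{-1}}\ls1,\qquad\norm{\dt\nabla g_\beta}_{X^{-1}}\le C_A&&(|\beta|\le n),\label{g2}\\
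&\norm{\hat g^\beta}_{\cH^{-1}}\ls1,\qquad\norm{\dt\hat g^\beta}_{\cH^{-1}}\le C_A&&(|\beta|\le k-1).\label{g3}
\end{align}
\end{lem}

\begin{proof}
By \eqref{L}, $g=J^{-1}w$ with $w=\p_3b-\rho a$. We have $\norm{w_\beta}_X\ls1$ for $|\beta|\le m-1=n+1$, and \eqref{g1} follows.

For \eqref{g2}, apply $\bp^\beta$ to
\[
\nabla g=w\,\nabla J^{-1}+J^{-1}\big(\p_3\nabla b-a\,\nabla\rho-\rho\,\nabla a\big)
\]
and use \eqref{prod}, \eqref{R} and \eqref{acc}. The highest tangential derivative of $\nabla v$ that occurs has order $|\beta|+1\le m-1$. After one more time derivative it has order at most $m$.

For \eqref{g3}, write
\[
\hat g^\beta=J^{-1}(w_\beta+\rho\,\dt v_\beta)+\sum_{0\ne\mu\le\beta}\binom\beta\mu(J^{-1})_\mu w_{\beta-\mu}.
\]
The factors $w_\beta+\rho\dt v_\beta$ and $w_{\beta-\mu}$ involve tangential derivatives of $v$, $f(t,\eta)$ and $\p_3b$ of order at most $k-1$. So they are $\ls1$ in $\cH^{-1}$, and their time derivatives are at most $C_A$ in $\cH^{-1}$. If $|\mu|\le n$, we estimate $(J^{-1})_\mu$ and its time derivative in $X^1$. If $|\mu|>n$, we estimate them in $L^2$, and $w_{\beta-\mu}$ and its time derivative in $X$. In both cases \eqref{prod} applies.
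\end{proof}

\section{Tangential energy estimates}

Fix $|\al|=k$ and put $\xi=\eta_\al$ and $c_\beta=\binom\al\beta$. Let $\sum'$ denote the sum over $\beta\le\al$ with $|\beta|\le n$. The good unknown for the total pressure is
\[
Q=q_\al-G,\qquad G={\sum}'c_\beta\,\eta_{\al-\beta}\cdot g_\beta .
\]
The term $\beta=0$ is Alinhac's correction. Let $H=Dg=D^2q$, which is a symmetric matrix.

\begin{lem}
We have
\begin{gather}
\rho\,\dt^2\xi-\p_3b_\al+J_\al g+JDQ+JH\xi=R^1+R^2,\label{mom}\\
\dt J_\al=JD\cdot V,\qquad V=\dt\xi+U,\qquad\qquad \Pi_\al=W''Z_\al+R^0,\label{mass}
\end{gather}
where
\begin{equation}\label{rem}
\begin{gathered}
\norm{(U,R^0)}_{L^2}+\norm{R^1}_{\cH^{-1}}\ls1,\\
\norm{(\dt U,\dt R^0,R^2)}_{L^2}+\norm U_{\cH^1}+\norm{\dt R^1}_{\cH^{-1}}\le C_A .
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Apply $\bp^\al$ to $\p_iq=\p_i\eta\cdot g$. Since $k=2n+1$, exactly one of $\beta$ and $\al-\beta$ has order at most $n$. Subtracting $\p_iG$ therefore leaves
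\[
\p_iQ={\sum}'c_\beta\big(\p_i\eta_\beta\cdot g_{\al-\beta}-\eta_{\al-\beta}\cdot\p_ig_\beta\big).
\]
The term $\beta=0$ contributes $g_\al-H\xi$ to $DQ$. Substituting for $g_\al$ in $\bp^\al$ of \eqref{L}, we obtain \eqref{mom} with right-hand side
\[
J{\sum_{\beta\ne0}}'c_\beta\big((D\eta_\beta)g_{\al-\beta}-(Dg_\beta)\eta_{\al-\beta}\big)-\sum_{\beta\ne0,\al}c_\beta J_\beta g_{\al-\beta}-\big[(\rho a)_\al-\rho\,\dt^2\xi\big].
\]
For $0<|\beta|\le n$, split $g_{\al-\beta}=\hat g^{\al-\beta}-\varrho\,\dt v_{\al-\beta}$. Let $R^2$ consist of the square bracket and the terms containing $\varrho\,\dt v_{\al-\beta}$. It involves $v$ and $f(t,\eta)$ up to order $k$, with bounded coefficients, so $\norm{R^2}_{L^2}\le C_A$. The remainder $R^1$ consists of three kinds of terms:
\begin{itemize}
\item $J(D\eta_\beta)\hat g^{\al-\beta}$ and $J_\beta\hat g^{\al-\beta}$ with $0<|\beta|\le n$, which lie in $X^1\cdot\cH^{-1}$;
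\item $J(Dg_\beta)\eta_{\al-\beta}$ with $0<|\beta|\le n$, which lies in $X^{-1}\cdot\cH^1$;
\item $J_\beta g_{\al-\beta}$ with $n<|\beta|<k$, which lies in $L^2\cdot X$.
\end{itemize}
By Section \ref{sec3}, each factor is $\ls1$ in the indicated space, and its time derivative is at most $C_A$ there. This proves the bounds for $R^1$.

Next, $\dt J_\al$ is a linear combination of the determinants $\det(\nabla\eta^1_\lambda,\nabla\eta^2_\mu,\nabla\eta^3_\nu)$ with $\lambda+\mu+\nu=\al+(1,0)$. We use the identity
\begin{equation}\label{null}
\det(\nabla\phi^1,\nabla\phi^2,\nabla\phi^3)=\Div(\phi^1\,\nabla\phi^2\times\nabla\phi^3),
\end{equation}
or a cyclic permutation of it, so that a factor of highest order carries no gradient. The other two factors then have order at most $(k+1)/2=m-1$. The three terms with a factor of order $k+1$ add up to $\Div(J(\nabla\eta)^{-1}\dt\xi)$. By Piola's identity $\Div(J(\nabla\eta)^{-1}w)=JD\cdot w$, we obtain $\dt J_\al=JD\cdot V$ with
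\[
U=\sum_{1\le|\lambda|\le k}\mathsf M^\lambda\eta_\lambda,\qquad \norm{\mathsf M^\lambda}_{X^1}\ls1,\qquad\norm{\dt\mathsf M^\lambda}_{X^1}\le C_A .
\]
The bounds for $U$ follow from Lemma \ref{transport} and \eqref{boot}.

Finally, by \eqref{W} and the chain rule, $R^0$ contains only tangential derivatives of $Z$ of order at most $k-1$. This gives the bounds for $R^0$.
\end{proof}

\begin{prop}\label{energy}
On $[0,T]$ we have $\mathcal E\ls1$.
\end{prop}

\begin{proof}
Multiply \eqref{mom} by $V$ and integrate. By \eqref{mass},
\[
\int(-\p_3b_\al+JDQ)\cdot V=\int\big(\Pi_\al\cdot\dt Z_\al+b_\al\cdot\p_3U+G\,\dt J_\al\big).
\]
Set
\begin{align*}
E&=\frac12\int\big(\rho|\dt\xi|^2+W''Z_\al\cdot Z_\al\big),\\
K&=\int\Big(\rho\,\dt\xi\cdot U+R^0\cdot Z_\al+GJ_\al+\frac12JH\xi\cdot\xi-R^1\cdot\xi\Big).
\end{align*}
Using the symmetry of $W''$ and $H$, we find
\begin{align*}
\frac d{dt}(E+K)=\int\Big(&\rho\,\dt\xi\cdot\dt U+\frac12\dt(W'')Z_\al\cdot Z_\al+\dt R^0\cdot Z_\al-b_\al\cdot\p_3U\\
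&+(\dt G-\dt\xi\cdot g)J_\al-J_\al\,g\cdot U+\frac12\dt(JH)\xi\cdot\xi-JH\xi\cdot U\\
&-\dt R^1\cdot\xi+R^1\cdot U+R^2\cdot V\Big).
\end{align*}
We have no bound for $g$ in $L^\infty$, so the cancellation in $\dt G-\dt\xi\cdot g$ is essential. This difference is a sum of products $\eta_\lambda\cdot g_\beta$ with $1\le|\lambda|\le k$ and $|\beta|\le n+1$. By \eqref{g1} and \eqref{trace}, it is at most $C_A$ in $L^2$, and so is $g\cdot U$. The two terms containing $H$ are controlled by \eqref{g2} and \eqref{prod}. All other terms are controlled by \eqref{rem}. Hence $\frac d{dt}(E+K)\le C_A$.

On the other hand, $\norm\xi_{L^2}\ls1$ and $\norm\xi_{\cH^1}\ls(1+E)^{1/2}$. By \eqref{trace}, \eqref{g1} and \eqref{g2},
\[
\norm G_{L^2}\ls(1+E)^{1/4},\qquad\Big|\int JH\xi\cdot\xi\Big|\ls(1+E)^{3/4}.
\]
Together with \eqref{rem}, this gives $|K|\ls(1+E)^{3/4}$. Since $E(0)\ls1$, integration in time yields
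\[
E\ls1+TC_A+(1+E)^{3/4},
\]
and so $E\ls1$. This bounds $v_\al$ and $Z_\al$ for $|\al|=k$. The other terms of $\mathcal E$ were bounded in Lemma \ref{transport}.
\end{proof}

\section{Normal derivative estimates}\label{sec5}

Let $\nu=(\nabla\eta)^{-T}e_2$. Up to terms in $\p_1w$ and $\p_3w$, the divergence $D\cdot w$ equals $\nu\cdot\p_2w$, and the curl $D\times w$ equals $\nu\times\p_2w$. Hence every vector field $w$ satisfies, pointwise,
\begin{equation}\label{alg}
|\nabla w|\ls|D\cdot w|+|D\times w|+|\p_1w|+|\p_3w| .
\end{equation}
We begin with the two curls and the velocity.

\begin{prop}\label{curls}
For $|\al|\le m$ we have $\norm{(\omega_\al,j_\al,\nabla v_\al)}_X\ls1$ on $[0,T]$.
\end{prop}

\begin{proof}
Apply $\bp^\al$ to the first two equations in \eqref{oj}. On the field line with label $x'$, the pair $(\omega_\al,j_\al)$ solves the same system with sources
\[
F^1_\al-[\bp^\al,\rho]\dt\omega,\qquad F^2_\al-[\bp^\al,\mathsf S]\dt j .
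\]
We claim that these have norm at most $T^{1/2}C_A$ in $L^1(\T_{x_3};L^2(0,T))$, uniformly in $x'$. By Leibniz' rule, \eqref{Phi} and \eqref{acc}, there are three kinds of terms.

(a) \emph{Terms bounded by $C_A$ in $X$ at each time.} These are the commutators and the derivatives of $\varrho\,a\times DJ$, of $\rho(\curl f)(t,\eta)$ and of the first term of $F^2$. For them the claim follows from the Cauchy--Schwarz inequality in $x_3$.

(b) \emph{Terms bounded pointwise by $C_A|\nabla\rho_\beta|$.} Since $\rho$ does not depend on time, the claim follows from \eqref{R}.

(c) \emph{Terms bounded pointwise by $C_A|w^1||w^2|$}, where $w^1,w^2$ are tangential derivatives of $\nabla v$ or $\nabla\Pi$, of orders at most $m/2$ and $m$ respectively. The inequality
\begin{equation}\label{supt}
\sup_{[0,T]}|w^1|\le|w^1(0)|+\int_0^T|\dt w^1|\,dt
\end{equation}
bounds $w^1$ by $C_A$ in $L^2_{x_3}L^\infty_t$. The factor $w^2$ is at most $T^{1/2}C_A$ in $L^2_{x_3}L^2_t$. This proves the claim.

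We have $|\dt\mathsf S|\ls1$. By \eqref{R} and \eqref{supt} applied to $\p_3\mathsf S$, we also have $\int_\T(|\p_3\rho|+\sup_t|\p_3\mathsf S|)\,dx_3\ls1$. Lemma \ref{side} therefore gives
\[
\norm{(\omega_\al,j_\al)}_X\ls1+T^{1/2}C_A\ls1 .
\]

Now apply \eqref{alg} to $v_\al$. By \eqref{Phi} and Lemma \ref{transport}, $\norm{[\bp^\al,D]v}_X\ls1$. Here, if $m$ derivatives fall on the coefficient, we estimate it in $X$ and $\nabla v$ in $L^\infty$. The functions $(D\cdot v)_\al=\dt(\log J)_\al$, $\p_1v_\al$ and $\p_3v_\al$ involve only tangential derivatives of $Y$ of order at most $m+2$, so they are $\ls1$ in $X$. Hence $\norm{\nabla v_\al}_X\ls1$.
\end{proof}

The same argument does not yet apply to $b$, because $\p_3b_\al$ is not a tangential derivative of $Y$. We estimate it through the total pressure.

\begin{prop}\label{low}
On $[0,T]$ we have $\mathcal L\ls1$.
\end{prop}

\begin{proof}
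Fix a time. It remains to bound $\Lambda=1+\sum_{|\al|=m}\norm{\nabla Z_\al}_X$. Let $|\al|=m$. Interpolating on each field line between $\norm{\nabla\eta_\al}_X\ls1$ and $\norm{\p_3\nabla\eta_\al}_X\le\Lambda$, we get
\begin{equation}\label{half}
\norm{\nabla\eta_\al}_{L^\infty}+\norm{\Phi_\al}_{L^\infty}\ls\Lambda^{1/2}
\end{equation}
for $\Phi$ as in \eqref{Phi}. From $\nabla q=(\nabla\eta)^Tg$, $\p_3b=Jg+\rho a$ and \eqref{g1}, it follows that
\[
\norm{(\nabla q_\al,\p_3b_\al)}_X\ls\norm{g_\al}_X+\Lambda^{1/2}.
\]
By Proposition \ref{curls}, $D\cdot b=0$ and \eqref{half}, the functions $D\cdot b_\al$ and $D\times b_\al$ are $\ls\Lambda^{1/2}$ in $X$. Also $\norm{\p_1b_\al}_X\ls1$. So \eqref{alg} gives $\norm{\nabla\Pi_\al}_X\ls\norm{g_\al}_X+\Lambda^{1/2}$. By \eqref{W}, $\nabla Z=(W'')^{-1}\nabla\Pi+\Phi$ for some $\Phi$. Consequently
\begin{equation}\label{Lam}
\Lambda\ls\Lambda^{1/2}+\sum_{|\al|=m}\norm{g_\al}_X .
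\end{equation}

Let $\chi$ be a smooth cutoff supported in the unit ball and equal to $1$ near $0$. For $0<r\le1$ put $N_r(z)=-\chi(z/r)/(4\pi|z|)$. Then $\Delta N_r=\delta_0-\phi_r$ with $\phi_r\in C_c^\infty(\R^3)$, and $|\nabla^lN_r(z)|\le C_l|z|^{-1-l}$ uniformly in $r$. Convolve this identity with $\nabla(q\circ\eta^{-1})$ and return to Lagrangian variables. Using \eqref{oj} and $Jg=\p_3b-\rho a$, we obtain
\begin{equation}\label{rep}
\begin{split}
g(x)={}&\int_{\R^3}\nabla N_r\big(\eta(x)-\eta(y)\big)\sigma(y)\,dy\\
&-\int_{\R^3}\big(b(y)\p_{y_3}+(\rho a)(y)\big)\big[\phi_r\big(\eta(x)-\eta(y)\big)\big]\,dy .
\end{split}
\end{equation}
Substitute $y=x-z$ and apply $\bp^\al$ with $z$ fixed. The second integral then contains only tangential derivatives of $Y$, $\rho$ and $a$ of order at most $m$. It is bounded by a constant $C(M,r)$.

For the first integral, the formula for $\sigma$, together with \eqref{R}, \eqref{acc}, \eqref{half}, Lemma \ref{transport} and Proposition \ref{curls}, gives
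\[
\norm{\sigma_\beta}_{L^\infty_\perp L^1}\ls1\quad(|\beta|<m),\qquad\norm{\sigma_\beta}_{L^\infty_\perp L^1}\ls\Lambda\quad(|\beta|=m).
\]
The map $\eta$ is bi-Lipschitz, and $|\eta_\beta(x)-\eta_\beta(x-z)|\le\norm{\nabla\eta_\beta}_{L^\infty}|z|$. So for $|\beta|\le m$,
\[
\big|\bp^\beta\big[\nabla N_r(\eta(x)-\eta(x-z))\big]\big|\ls\big(1+\norm{\nabla\eta_\beta}_{L^\infty}\big)\,|z|^{-2}\,\mathbf 1_{\{|z|\ls r\}} .
\]
The $L^2(dz_3)$ norm of $|z|^{-2}$ is $C|z'|^{-3/2}$, and the integral of the latter over $\{|z'|\ls r\}$ is $\ls r^{1/2}$. By Young's inequality in $x_3$, convolution with $|z|^{-2}\mathbf 1_{\{|z|\ls r\}}$ therefore maps $L^\infty_\perp L^1$ to $X$ with norm $\ls r^{1/2}$. In each term of Leibniz' formula at most one factor has order $m$. Hence
\[
\norm{g_\al}_X\ls r^{1/2}\Lambda+C(M,r).
\]
Insert this in \eqref{Lam} and choose $r$ small in terms of $M$. This gives $\Lambda\ls1$.
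\end{proof}

\begin{prop}\label{inter}
On $[0,T]$ we have $\mathcal I\ls1$.
\end{prop}

\begin{proof}
Fix $0<h\le1$, and put $\tau=h^{1/(k-m)}$ and $w=\Delta_hY$. We must show that
\begin{equation}\label{goal}
\norm{w_\al(t)}_{L^2}\ls\tau^{k-|\al|},\qquad m\le|\al|\le k .
\end{equation}
This holds for $|\al|=k$ by Proposition \ref{energy}, for $|\al|=m$ by Proposition \ref{low}, and at $t=0$ by \eqref{boot}.

If $t\le\tau$, then \eqref{goal} follows from Taylor's formula at $t=0$, with remainder of order $k-|\al|$.

If $t\ge\tau$, choose $\beta\le\al$ with $|\beta|=m$. Consider the $L^2$-valued function $(t',s)\mapsto w_\beta(t',\cdot+se_1)$ on the square $[t-\tau,t]\times[0,\tau]$. It is $\ls\tau^{k-m}$, and its derivatives of order $k-m$ are $\ls1$. By the inequality for intermediate derivatives, rescaled from the unit square, its derivatives of order $l$ are $\ls\tau^{k-m-l}$. Taking $l=|\al|-m$ gives \eqref{goal}.
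\end{proof}

\section{Uniform lifespan of smooth solutions}

In the variables $(P,u,B,S)$, system \eqref{MHD} is symmetric hyperbolic. We use the classical local theory \cite[Chapter 2]{M} in its periodic form. Smooth data with $\varrho,P>0$ and $\Div B=0$ have a unique smooth local solution. It can be continued as long as $(\varrho,u,B,P)$ stays bounded in $W^{1,\infty}$ and $\varrho,P$ stay away from zero.

\begin{proof}[Proof of Theorem \ref{uniform}]
By Propositions \ref{energy}, \ref{low} and \ref{inter}, there is $C_0=C_0(M)\ge M$ such that \eqref{boot} with $T\le T_*(A)$ implies $\cN\le C_0$ on $[0,T]$. Take $A=2C_0$ and $T_0=T_*(A)$. For a smooth solution $\cN$ is continuous in time. Hence $\cN\le C_0$ for as long as $t\le T_0$ and the solution exists.

It remains to check the continuation criterion. Here the bounds may depend on $\norm{\nabla\rho}_{L^\infty}$. We already know that $v$, $\nabla v$ and $b$ are bounded, and that $\varrho$ and $p$ are bounded above and below.

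By \eqref{oj}, $\p_3j=\rho\dt\omega-F^1$ is bounded in $L^\infty_\perp L^1$. Since $j$ is bounded in $X$, it is bounded in $L^\infty$. Then \eqref{Dp} bounds $\nabla p$, and therefore $\nabla J$ and $\nabla\varrho$. By \eqref{CZ} with $r=8$, $\sigma$ is bounded in $L^4$. Elliptic regularity for $\Delta(q\circ\eta^{-1})=(\sigma/J)\circ\eta^{-1}$ and the embedding $W^{1,4}\subset L^\infty$ show that $g$ is bounded. So $\p_3b=Jg+\rho a$ is bounded. As $\p_1b$ is bounded by \eqref{Phi}, inequality \eqref{alg} bounds $\nabla b$. The solution therefore extends to $[0,T_0]$.
\end{proof}

\section{Local well-posedness for rough densities}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: existence.} Take smooth data $(\rho^\nu,\eta_0^\nu,v_0^\nu)$ as in the definition of compatibility, and let $\eta^\nu$ be the solutions given by Theorem \ref{uniform}. They obey the bounds of Definition \ref{regular} uniformly in $\nu$; note that the bound for $j^\nu$ in $L^\infty$ obtained above depends only on $M$.

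Along a subsequence, $\eta^\nu$ converges uniformly, with two time derivatives, to a uniformly bi-Lipschitz map $\eta$. The minors of $\nabla\eta^\nu$ converge weakly-$*$ to those of $\nabla\eta$. The sequence $Z^\nu$ is bounded in $L^\infty\cap H^1((0,T_0)\times\T^3)$, so $Z^\nu\to Z$ and $\Pi^\nu\to\Pi$ strongly in $L^2$. The identity
\[
JD_iw=\sum_l\p_l\big(w\,(\cof\nabla\eta)_{il}\big)
\]
allows us to pass to the limit in $Jg$ and in $Jj$. Thus $\eta$ is a regular solution. The bound for $\cN$ follows by lower semicontinuity, after enlarging $C_0$. The smooth triples $(\rho^\nu,\eta^\nu(t),v^\nu(t))$ show that the state at time $t$ is $C_0$-compatible.

It remains to prove (ii), which implies uniqueness. From now on, constants depend on the quantities listed in (ii).

\emph{Step 2: the structure of $\nabla g$.} Let $\mathcal D$ be the class of distributions $\p_3\Theta+\Theta'$ such that, uniformly in time,
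\begin{equation}\label{D}
\Theta,\dt\Theta\in X,\qquad\norm\Theta_{L^r}\le Cr\quad(2\le r<\infty),\qquad\Theta',\dt\Theta'\in L^\infty .
\end{equation}
If $w$ and $\dt w$ are bounded in $L^\infty_\perp L^1$, then $w\in\mathcal D$: take for $\Theta'$ the mean of $w$ in $x_3$, and for $\Theta$ a primitive of $w-\Theta'$. Apply this to the gradients of mollifications of $\rho$ and pass to a weak-$*$ limit. This shows that $\nabla\rho\in\mathcal D$, with $\Theta$ and $\Theta'$ bounded and independent of time.

Since $\mu\p_3\Theta=\p_3(\mu\Theta)-\Theta\p_3\mu$, the class $\mathcal D$ is stable under multiplication by functions $\mu$ such that $\mu$ and $\dt\mu$ are bounded in $X^1$. The entries of $a/J$ and $\cof\nabla\tilde\eta$ are such multipliers.

Now $g=J^{-1}\p_3b-\rho a/J$, so $g$ and $\dt g$ are bounded in $X$, and
\[
\p_ig=\p_3(J^{-1}\p_ib)+\p_iJ^{-1}\p_3b-\p_3J^{-1}\p_ib-\frac aJ\,\p_i\rho-\rho\,\p_i\Big(\frac aJ\Big).
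\]
This identity is justified by mollifying $J^{-1}$, $b$ and $a/J$, which belong to $H^1(\T^3)$. The first term on the right lies in $\mathcal D$ by \eqref{CZ}, and the others by the preceding remarks. Writing $\tilde D$ for the gradient associated with $\tilde\eta$, we conclude that
\[
\tilde J\tilde Dg=\p_3\Theta+\Theta'
\]
for matrices $\Theta,\Theta'$ satisfying \eqref{D}.

\emph{Step 3: the equations for the difference.} Write $\delta w=\tilde w-w$, $\xi=\delta\eta$ and $Q=\delta q-\xi\cdot g$. From $\p_iq=\p_i\eta\cdot g$ we get
\[
\p_iQ=\p_i\tilde\eta\cdot\delta g-\xi\cdot\p_ig\in\cH^{-1}.
\]
Subtracting the two equations \eqref{L} then gives, in $\cH^{-1}$,
\begin{equation}\label{diff}
\tilde\rho\,\dt^2\xi-\p_3\delta b+g\,\delta J+\tilde J\tilde DQ+(\p_3\Theta)\xi=R,
\end{equation}
where $R=\tilde\rho\,(f(t,\tilde\eta)-f(t,\eta))-a\,\delta\rho-\Theta'\xi$ satisfies $\norm R_{L^2}\le Cd$.

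The derivative $\dt J$ is a sum of three determinants, each linear in $\nabla v$. In the difference $\dt\tilde J-\dt J$, first replace $\tilde v$ by $v$, and then replace the components of $\tilde\eta$ by those of $\eta$, one at a time. Identity \eqref{null} holds for Lipschitz functions, so
\[
\dt\delta J=\Div\big(\tilde J(\nabla\tilde\eta)^{-1}V\big),\qquad V=\dt\xi+U,\qquad U=\mathsf M\xi,
\]
with $\mathsf M$ bounded in $X^1$ and $\dt\mathsf M$ bounded in $L^\infty$. In particular $V\in\cH^1$. Since $Q\in L^2$ and $\nabla Q\in\cH^{-1}$, mollifying $Q$ shows that
\[
\langle\tilde J\tilde DQ,V\rangle=-\int Q\,\dt\delta J .
\]
Finally, $\delta\Pi=\overline W\delta Z$, where $\overline W=\int_0^1W''(x,Z+s\,\delta Z)\,ds$. This matrix is symmetric and uniformly positive definite, and $\dt\overline W$ is bounded.

\emph{Step 4: the estimate.} Pair \eqref{diff} with $V$. The matrix $\Theta$ need not be symmetric, so we use
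\[
\langle(\p_3\Theta)\xi,\dt\xi\rangle=-\frac d{dt}\int\Theta\xi\cdot\p_3\xi+\int\big((\dt\Theta)\xi\cdot\p_3\xi+\Theta\dt\xi\cdot\p_3\xi-\Theta\p_3\xi\cdot\dt\xi\big).
\]
Define
\begin{align*}
y={}&\frac12\int\big(\tilde\rho|\dt\xi|^2+\overline W\delta Z\cdot\delta Z\big)+L\norm\xi_{L^2}^2+\norm{\delta\rho}_{L^2}^2\\
&+\int\big(\tilde\rho\,\dt\xi\cdot U+(\xi\cdot g)\,\delta J-\Theta\xi\cdot\p_3\xi\big).
\end{align*}
By \eqref{trace}, $y$ is comparable to $d^2$ if the constant $L$ is large. As in Proposition \ref{energy}, the two terms containing $(\dt\xi\cdot g)\delta J$ cancel, and we obtain
\begin{align*}
y'={}&\int\Big(\tilde\rho\,\dt\xi\cdot\dt U+\frac12(\dt\overline W)\delta Z\cdot\delta Z-\delta b\cdot\p_3U+(\xi\cdot\dt g-g\cdot U)\delta J+R\cdot V+2L\xi\cdot\dt\xi\Big)\\
&-\langle(\p_3\Theta)\xi,U\rangle-\int(\dt\Theta)\xi\cdot\p_3\xi+\int\big(\Theta\p_3\xi\cdot\dt\xi-\Theta\dt\xi\cdot\p_3\xi\big).
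\end{align*}
By \eqref{prod} and \eqref{trace}, every term except the last integral is at most $Cy$. The function $|\dt\xi||\p_3\xi|$ is bounded, and its integral is at most $Cy$. H\"older's inequality and \eqref{D} therefore give
\[
y'\le Cy+Cr\,y^{1-1/r}\qquad\text{for all }r\ge2 .
\]
The function $y$ is bounded. Taking $r=2+\log_+(1/y)$ gives $y'\le Cy\,(2+\log_+(1/y))$. Osgood's lemma yields $y(t)\le Cy(0)^\theta$ with $\theta=e^{-CT}$, and \eqref{stab} follows.
\end{proof}

\section{Necessity of the Lipschitz condition}

\begin{proof}[Proof of Theorem \ref{sharp}]
By continuity in time, \eqref{Dp} and the spatial bounds of Definition \ref{regular} for $a$, $Z$ and $j$ hold at every time. Fix the time in the statement and put $w=a\cdot b$. Then $\nabla w\in X$. Hence $w$ is continuous, and $x'\mapsto w(x',\cdot)$ is Lipschitz with values in $L^2$. The function
\[
\Psi(x',s)=\int_{c_1}^sw(x',x_3)\,dx_3
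\]
is thus Lipschitz in $x'$, uniformly in $s$. Moreover, $|\p_s\Psi|\ge c>0$ near $(x_*',\varphi(x'_*))$.

Integrating the second identity of \eqref{Dp} along a field line gives
\[
p(x',c_1)-p(x',c_2)=\rho_+\Psi(x',c_2)+(\rho_--\rho_+)\Psi(x',\varphi(x')).
\]
The pressure is Lipschitz, so $x'\mapsto\Psi(x',\varphi(x'))$ is Lipschitz. Since $\varphi$ is continuous, for $x',y'$ near $x_*'$ we conclude that
\[
c\,|\varphi(x')-\varphi(y')|\le|\Psi(x',\varphi(x'))-\Psi(x',\varphi(y'))|\le C|x'-y'| .\qedhere
\]
\end{proof}

\appendix

\section{Smoothing the initial data}

\begin{proof}[Proof of Proposition \ref{data}]
(i) The boundary of $\Omega_i$ lies in $\Gamma_0$, which has finite length. So $\Omega_i$ has finite perimeter, and $|\nabla\mathbf 1_{\Omega_i}|$ is at most the length measure on $\Gamma_0$. The part of $\Gamma_0$ over an open set $I\subset\T_{x_2}$ has length at most $C|I|$, because the graphs are Lipschitz.

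Define $\rho^\epsilon$ by mollifying each $\mathbf 1_{\Omega_i}$ in \eqref{network} at scale $\epsilon$. Then $\rho^\epsilon\to\rho$ in $L^2$, and $\rho^\epsilon\in\cR(M)$ with $M$ independent of $\epsilon$. Since $\rho^\epsilon=\rho$ at distance more than $\epsilon$ from $\Gamma$, we also have
\begin{equation}\label{blow}
|\nabla^l(1/\rho^\epsilon)(x)|\le C_l\dist(x,\Gamma)^{-l},\qquad l\ge0,
\end{equation}
uniformly in $\epsilon$.

Call a family of smooth functions $w^\epsilon$ \emph{uniformly flat} if $|\nabla^lw^\epsilon|\le C_{l,s}\dist(x,\Gamma)^s$ for all $l,s\ge0$, with constants independent of $\epsilon$. By \eqref{blow}, division by $\rho^\epsilon$ preserves this property.

Let $\eta^\epsilon$ be the smooth solution with data $(\rho^\epsilon,\eta_0,v_0)$, and put $\zeta_l^\epsilon=\dt^l(\eta^\epsilon-\bar\eta)|_{t=0}$. We show by induction that each $\zeta^\epsilon_l$ is uniformly flat. This holds for $l=0,1$ by assumption. The expression $\mathcal F(\eta)=\p_3b-Jg$ is a smooth function of $(x,\nabla\eta,\nabla^2\eta)$ and does not involve $\rho$. Since $\bar\eta$ is inertial,
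\[
\zeta^\epsilon_{l+2}=\dt^l\big[f(t,\eta^\epsilon)\big]_{t=0}+\frac1{\rho^\epsilon}\,\dt^l\big[\mathcal F(\eta^\epsilon)-\mathcal F(\bar\eta)\big]_{t=0}.
\]
Suppose that $\zeta_0^\epsilon,\dots,\zeta_l^\epsilon$ are uniformly flat. Each term in the expansion of the first bracket contains a derivative of $f$ at $(0,\eta_0(x))$, so this contribution is uniformly flat. The derivative of the second bracket is a fixed smooth function of $x$ and of spatial derivatives of $\zeta^\epsilon_0,\dots,\zeta^\epsilon_l$, and it vanishes when these derivatives vanish. So it is uniformly flat as well. This completes the induction.

In particular, all time derivatives of $\eta^\epsilon$ at $t=0$ are bounded in every $C^l$ norm, uniformly in $\epsilon$. Hence $\cN^\epsilon(0)$ is bounded.

(ii) Mollify $\rho$. By the same recursion with $\bar\eta=x$, all time derivatives of $\eta^\epsilon$ of positive order vanish at $t=0$. So $\cN^\epsilon(0)$ is an absolute constant.
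\end{proof}

\section{Sidewise energy estimates}

The following lemma is a version of the classical estimate in which the roles of time and space are exchanged; see \cite{FZ} and the references there.

\begin{lem}\label{side}
Let $T\le1$, and let $(\omega,j)$ be a smooth solution on $[0,T]\times\T$ of
\[
\rho(s)\,\dt\omega-\p_sj=F^1,\qquad\mathsf S(t,s)\,\dt j-\p_s\omega=F^2,
\]
where $\rho$ is a scalar and $\mathsf S$ is a symmetric matrix. Assume that
\[
K^{-1}\le\rho\le K,\qquad K^{-1}I\le\mathsf S\le KI,\qquad|\dt\mathsf S|\le K,\qquad\int_\T\Big(|\rho'|+\sup_t|\p_s\mathsf S|\Big)ds\le K .
\]
Then
\[
\sup_{[0,T]}\norm{(\omega,j)}_{L^2(\T)}\le C(K)\Big(\norm{(\omega,j)(0)}_{L^2(\T)}+\norm{(F^1,F^2)}_{L^1(\T;L^2(0,T))}\Big).
\]
\end{lem}

\begin{proof}
The energy density $e=\frac12(\rho|\omega|^2+\mathsf Sj\cdot j)$ satisfies
\begin{align}
\dt e-\p_s(\omega\cdot j)&=\tfrac12(\dt\mathsf S)j\cdot j+F^1\cdot\omega+F^2\cdot j,\label{et}\\
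\p_se-\dt(\rho\,\omega\cdot\mathsf Sj)&=\tfrac12\big(\rho'|\omega|^2+(\p_s\mathsf S)j\cdot j\big)-\rho\,\omega\cdot(\dt\mathsf S)j-\rho\,\omega\cdot F^2-\mathsf Sj\cdot F^1.\label{es}
\end{align}
Put $E(t)=\int_\T e\,ds$ and $\Xi(s)=\int_0^Te\,dt$, with maxima $E_*$ and $\Xi_*$. Let $F_*$ be the norm of the source in the statement.

Integrating \eqref{es} in time gives
\[
|\Xi'(s)|\le C\Big(e(0,s)+e(T,s)+\big(1+|\rho'|+\sup_t|\p_s\mathsf S|\big)\Xi(s)+\norm{(F^1,F^2)(\cdot,s)}_{L^2(0,T)}\Xi_*^{1/2}\Big).
\]
We have $\min\Xi\le\int_\T\Xi\,ds\le E_*$. Gronwall's inequality in $s$, started at a minimum point of $\Xi$, yields $\Xi_*\le C(E_*+F_*\Xi_*^{1/2})$. Hence $\Xi_*\le C(E_*+F_*^2)$.

Now \eqref{et} and Gronwall's inequality in $t$ give
\[
E_*\le C\big(E(0)+F_*\Xi_*^{1/2}\big)\le C\big(E(0)+F_*E_*^{1/2}+F_*^2\big).
\]
Therefore $E_*\le C(E(0)+F_*^2)$.
\end{proof}

\end{document}
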